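\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\RS}{\mathsf{RS}}
\newcommand{\one}{\mathbf{1}}

\title{Edge-Weighted Online Stochastic Matching:\\ A Re-solving Algorithm and New Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study edge-weighted online bipartite matching in the known I.I.D.\ model. For integral arrival rates, the best competitive ratio has been the $0.705$ of Brubach, Sankararaman, Srinivasan and Xu (ESA 2016). We improve it to $0.779$, and we lower the upper bound from $1-e^{-2}\approx0.865$ to $0.842$.

We also remove the assumption on the rates. For arbitrary rates we achieve $0.700$, improving the $0.662$ of Yan (ICALP 2026). No algorithm achieves $0.703$ in this setting (Huang, Shu and Yan, STOC 2022), so the optimal ratio is now known to within $0.003$.

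Both guarantees come from one polynomial-time algorithm. At each arrival it re-solves a fractional matching LP on the unmatched vertices, with a capacity that grows over time. The analysis starts from the Poisson--exponential duality of D\"utting, Feldman and Molina. We integrate the dual prices of the LP along a path of capacities, which reduces the competitive ratio to an inequality about one monotone function of one variable.
\end{abstract}

\section{Introduction.}

In online bipartite matching, one side of a graph is known in advance and the other side arrives one vertex at a time. Each arrival must be matched or rejected on the spot. The standard application is advertising, where the offline vertices are advertisers and the arrivals are page views. Since traffic can be forecast, Feldman et al.~\cite{FMMM} proposed the \emph{known I.I.D.}\ model, in which arrivals are independent samples from a given distribution over types.

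In the \emph{edge-weighted} version, the revenue of a match depends on both endpoints. An algorithm may then have to reject a cheap arrival in order to keep a vertex for a more valuable one. For \emph{integral arrival rates}, Haeupler, Mirrokni and Zadimoghaddam~\cite{HMZ} obtained a ratio of $0.667$, and Brubach et al.~\cite{BSSX} obtained $0.705$. Both algorithms follow two or three matchings that are chosen before the first arrival.

Our algorithm instead recomputes a fractional matching at every arrival. It limits the rate at which any offline vertex can be matched, and it relaxes this limit as the deadline approaches. We compare it with the exact expected offline optimum rather than with an LP relaxation.

\section{Preliminaries and technical challenges.}

An instance has a finite set $U$ of offline vertices, a finite set $V$ of types with \emph{arrival rates} $r_v>0$, and weights $w_{uv}\ge0$. Non-edges have weight $0$. There are $n=\sum_v r_v$ rounds, and in each round an independent arrival has type $v$ with probability $r_v/n$. Each offline vertex and each arrival can be matched at most once, and matches are final. The rates are \emph{integral} if every $r_v$ is an integer. The only consequence of integrality that we use is $r_v\ge1$.

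\textbf{Competitive ratio.} An algorithm is $\alpha$-competitive if $\E[\ALG]\ge\alpha\,\E[\OPT]$ on every instance, where $\OPT$ is the maximum weight of a matching of the realized arrivals.

\textbf{Asymptotic assumption and notation.} As in~\cite{BSSX}, ratios are stated for $n\to\infty$. We prove the guarantees in the \emph{Poisson model}, where type $v$ arrives according to an independent Poisson process of rate $r_v$ on $[0,1]$. By Lemma~\ref{lem:transfer}, they hold for $n$ rounds up to an additive $O(n^{-1/2})$. We write $\one_R$ for the indicator vector of a set $R$ and $|\cdot|$ for Lebesgue measure. The operations $\wedge$, $\vee$ and $(\cdot)^+$ act coordinatewise.

\subsection{LP benchmark.}

For a vector of capacities $c\in\mathbb R_{\ge0}^U$, let $M(c)$ be the value of the following program $\LP(c)$:
\[
\text{maximize }\sum_{u,v}w_{uv}f_{uv}\quad\text{subject to}\quad
\sum_v f_{uv}\le c_u\ \ \forall u,\qquad \sum_u f_{uv}\le r_v\ \ \forall v,\qquad f\ge0 .
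\]
The function $M$ is nondecreasing, concave and piecewise linear. By LP duality,
\begin{equation}\label{eq:dual}
M(c)=\min_{q\ge0}\ \{c\cdot q+\Phi(q)\},\qquad\text{where}\quad \Phi(q)=\sum_v r_v\max_u\,(w_{uv}-q_u)^+ .
\end{equation}
Throughout, $Z=(Z_u)_{u\in U}$ is a vector of independent exponential variables with mean $1$.

\begin{lemma}[D\"utting, Feldman and Molina~\cite{DFM}]\label{lem:duality}
In the Poisson model, $\E[\OPT]=\E[M(Z)]$.
\end{lemma}

To keep the paper self-contained, Appendix~\ref{apx:duality} gives a short proof by a different method.

\subsection{Overview of the algorithm and contributions.}

Table~\ref{tab} lists the results. Their proofs have to deal with three difficulties.

First, neighbors of a type tend to be matched together, and this correlation is hard to track. Capping the rate at which each vertex is matched avoids the issue, since the unmatched set then contains a set of independent survivors (Lemma~\ref{lem:reward}).

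Second, Lemma~\ref{lem:duality} is used in~\cite{DFM} to control how often each offline vertex is matched. With edge weights it also matters which type the vertex is matched to. We therefore split the offline optimum among pairs consisting of an offline vertex and a price level. Each pair is described by a function of one variable, which we call its \emph{profile} (Section~\ref{sec:profiles}).

Third, the analysis must detect integral rates. We choose the splitting so that, when all rates are at least $1$, a profile has slope at least $1/2$ whenever its value is strictly between $0$ and $1$ (Lemma~\ref{lem:shape}). This property accounts for the difference between $0.700$ and $0.779$.

\begin{table}[h]
\centering
\caption{Summary of contributions for edge-weighted matching.}\label{tab}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}\hline
Problem & Previous work & This paper\\\hline
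Integral rates, algorithm (Section~\ref{sec:int}) & $0.705$ \cite{BSSX} & $0.779$\\\hline
Integral rates, upper bound (Section~\ref{sec:hard}) & $1-e^{-2}\approx0.865$ \cite{MOS} & $0.842$\\\hline
Arbitrary rates, algorithm (Section~\ref{sec:gen}) & $0.662$ \cite{Yan26} & $0.700$\\\hline
Arbitrary rates, upper bound & $0.703$ \cite{HSY} & --\\\hline
\end{tabular}
\end{table}

\subsection{Running time of the algorithm.}

The algorithm solves one transportation problem per arrival, so it runs in polynomial time. The vector $Z$ appears only in the analysis.

\subsection{Related work.}

\textbf{Related work in the edge-weighted setting.} For integral rates, a recent account~\cite{FLW} still lists the bounds of~\cite{BSSX} and~\cite{MOS} as the best known. For arbitrary rates, Yan~\cite{Yan24} first beat $1-1/e$ with a ratio of $0.645$. This was improved to $0.650$ in~\cite{FQWZ} and to $0.662$ in~\cite{Yan26}. These three papers use the LP of Jaillet and Lu~\cite{JL}, against which $0.663$ is impossible~\cite{Yan26}.

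\textbf{Related work in the vertex-weighted and unweighted settings.} For integral rates, Brubach et al.~\cite{BSSX} achieve $0.7299$, building on~\cite{JL}. D\"utting, Feldman and Molina~\cite{DFM} recently proved that the optimal unweighted ratio for arbitrary rates is $1-e^{1-e}\approx0.8206$. Their guarantee holds for each offline vertex separately, so it covers vertex weights. Their algorithm is not polynomial-time, and they leave guarantees for edge weights open. For vertex weights and integral rates our $0.779$ is below their ratio, but it is the best polynomial-time guarantee that we know of.

\textbf{Sources of the techniques.} The paper~\cite{DFM} is the closest to ours in method. Besides Lemma~\ref{lem:duality}, we take two ideas from it: averaging an offline allocation over the capacities of the surviving vertices, and the differential equation $\theta'=1+\theta$. Fixing a time-dependent acceptance rate in advance is familiar from the I.I.D.\ prophet inequality~\cite{CFHOV}. The lattice structure of prices is classical~\cite{SS,Topkis}. Splitting a value by integrating prices along a path goes back to Aumann and Shapley~\cite{AS}.

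\section{The re-solving algorithm.}

\subsection{Algorithm $\RS$.}

A \emph{schedule} is a continuous, strictly increasing, piecewise continuously differentiable function $\theta$ on $[0,1]$ with $\theta(0)=0$ and bounded derivative. We associate with it
\[
H(t)=\theta'(t),\qquad x(t)=1-e^{-\theta(t)},\qquad \tau(s)=\big|\{t\in[0,1]:\theta(t)<s\}\big| .
\]
Thus $x'=He^{-\theta}$. The function $\tau$ is the inverse of $\theta$ on $[0,\theta(1)]$ and equals $1$ afterwards.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{\textbf{Algorithm $\RS[\theta]$.} When a vertex of type $v$ arrives at time $t$:
\begin{enumerate}
\item Let $F$ be the set of unmatched offline vertices. Compute an optimal solution $f$ of $\LP(H(t)\one_F)$, by a fixed rule that does not depend on $v$ and uses no pair of weight $0$.
\item Match the arrival to $u$ with probability $f_{uv}/r_v$. Reject it with the remaining probability.
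\end{enumerate}}}
\medskip

\begin{lemma}\label{lem:reward}
In the Poisson model, $\RS[\theta]$ satisfies
$\displaystyle \E[\ALG]\ge\int_0^1\E\big[M\big(H(t)\one_{\{u:Z_u>\theta(t)\}}\big)\big]\,dt$.
\end{lemma}

\begin{proof}
Given the past, the algorithm collects weight at rate $M(H(t)\one_{F(t)})$. It matches each $u\in F(t)$ at rate $\sum_v f_{uv}\le H(t)$. For the analysis, maintain a set $R(t)\subseteq F(t)$ with $R(0)=U$. A vertex $u$ leaves $R$ when it is matched, or when an auxiliary clock of rate $H(t)-\sum_v f_{uv}$ rings.

Whatever the history, every vertex of $R$ leaves at rate exactly $H(t)$, and no two leave together. So $R$ is the Markov chain in which vertices leave independently at rate $H(t)$. Hence $R(t)$ has the law of $\{u:Z_u>\theta(t)\}$. The claim follows because $M$ is nondecreasing.
\end{proof}

For $n$ rounds, the algorithm samples the points $T_1<T_2<\cdots$ of a Poisson process of rate $n$. It treats the $k$th arrival as occurring at time $T_k$, and rejects it if $T_k>1$.

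\begin{lemma}\label{lem:transfer}
If $\RS[\theta]$ is $\alpha$-competitive in the Poisson model, then it is $(\alpha-O(n^{-1/2}))$-competitive for $n$ rounds.
\end{lemma}

Transfers of this kind are known~\cite{Yan26,DFM}. A proof for our algorithm is in Appendix~\ref{apx:transfer}.

\subsection{Prices and profiles.}\label{sec:profiles}

We lower all capacities from $Z$ to $0$ at the same speed, along the path $(Z-a)^+$ with $a\ge0$, and record the dual prices on the way.

\begin{lemma}\label{lem:prices}
The minimum in~\eqref{eq:dual} has a coordinatewise least minimizer $\pi(c)$. It is nonincreasing in $c$, and $\pi_u(c)$ is the right derivative of $M$ in $c_u$. Moreover, for all vectors $Z\ge0$ and $q\ge0$,
\begin{equation}\label{eq:path}
M(Z)=\sum_u\int_0^{Z_u}\pi_u\big((Z-a)^+\big)\,da,\qquad
\Phi(q)\ge\sum_u\int_0^{Z_u}\Big(\pi_u\big((Z-a)^+\big)-q_u\Big)^+da .
\end{equation}
\end{lemma}

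\begin{proof}
Consider a term $\max_u(w_{uv}-p_u)^+$ of $\Phi$. Its value at $p\wedge p'$ is the larger of its values at $p$ and $p'$, and its value at $p\vee p'$ is at most the smaller. Writing $L_c(p)=c\cdot p+\Phi(p)$, we get for $c\le c'$
\begin{equation}\label{eq:lattice}
L_{c'}(p\wedge p')+L_c(p\vee p')\le L_{c'}(p')+L_c(p).
\end{equation}
With $c=c'$, this shows that the closed set of minimizers is closed under $\wedge$. It therefore has a least element. With $p=\pi(c)$ and $p'=\pi(c')$, it shows that $p\wedge p'$ minimizes $L_{c'}$, so $\pi(c')\le\pi(c)$. The right derivative of~\eqref{eq:dual} in $c_u$ is the smallest $u$th coordinate of a minimizer, which is $\pi_u(c)$.

Now fix $q$, and let $M_q(c)=\min_{p\ge q}\{c\cdot(p-q)+\Phi(p)\}$. Suppose that $p$ attains this minimum. Since $p\vee\pi(c)\ge q$, we have $L_c(p\vee\pi(c))\ge L_c(p)$. By~\eqref{eq:lattice}, $p\wedge\pi(c)$ is then an unconstrained minimizer of $L_c$. Hence $p\ge\pi(c)$, and so $p-q\ge(\pi(c)-q)^+$.

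The function $a\mapsto M_q((Z-a)^+)$ is continuous and piecewise linear, and it vanishes for large $a$. Outside finitely many points, its derivative is $-\sum_{u:Z_u>a}(p_u-q_u)$ for any minimizer $p$ at $c=(Z-a)^+$. Integrate over $a$. For $q=0$ and $p=\pi(c)$, this gives the identity in~\eqref{eq:path}. For general $q$ it gives the inequality, because $M_q(Z)\le\Phi(q)$.
\end{proof}

Fix a vertex $u$, a price level $z>0$, and the other coordinates $Z_{-u}$. Define the \emph{profile}
\[
Y_{u,z}(s)=\Big|\big\{a\in[0,s]:\ \pi_u\big(s-a,\,(Z_{-u}-a)^+\big)>z\big\}\Big| ,\qquad s\ge0 .
\]
It is the amount of $u$'s capacity that is priced above $z$ along the path when $Z_u=s$. By Fubini's theorem, \eqref{eq:path} becomes
\begin{equation}\label{eq:layers}
M(Z)=\sum_u\int_0^\infty Y_{u,z}(Z_u)\,dz,\qquad
\Phi(q)\ge\sum_u\int_{q_u}^\infty Y_{u,z}(Z_u)\,dz .
\end{equation}

\begin{lemma}\label{lem:shape}
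Every profile $Y$ has the following properties.
\begin{itemize}
\item[\textbf{(P1)}] $Y$ is nondecreasing and $0\le Y(s)\le s$.
\item[\textbf{(P2)}] Suppose that all $r_v\ge1$. If $s<s'$, $Y(s)>0$ and $Y(s')<1$, then $Y(s')-Y(s)\ge(s'-s)/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T(a)$ be the smallest maximizer of the concave function $s\mapsto M(s,(Z_{-u}-a)^+)-zs$ on $[0,\infty)$. By Lemma~\ref{lem:prices}, $\pi_u(s,(Z_{-u}-a)^+)>z$ holds exactly when $s<T(a)$, and $T$ is nondecreasing. Therefore
\[
Y(s)=s-a(s),\qquad\text{where}\quad a(s)=\inf\{a\ge0:\ a+T(a)>s\}\in[0,s].
\]
Let $s<s'$, $a=a(s)$ and $a'=a(s')\ge a$. If $a=a'$, then $Y(s')-Y(s)=s'-s$. Otherwise $s<b+T(b)\le s'$ for all $b\in(a,a')$, and letting $b$ tend to the endpoints gives
\begin{equation}\label{eq:sandwich}
Y(s)\le T(a+)\le T(a'-)\le Y(s').
\end{equation}
This proves (P1).

For (P2), modify $\LP((Z_{-u}-b)^+)$ by giving $u$ unlimited capacity and lowering its weights by $z$. Then $T(b)$ is the least flow into $u$ among the optimal solutions, and it is attained at a vertex $f$ of the feasible polytope. Consider the component of $u$ in the support of $f$. Every other node of this component has a tight constraint. Otherwise we could perturb $f$ in both directions, with alternating signs along a path from $u$ to a slack node. Hence
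\begin{equation}\label{eq:cluster}
T(b)=\sum_{v\in B}r_v-\sum_{u'\in A}(Z_{u'}-b)^+
\end{equation}
for some $B\subseteq V$ and $A\subseteq U\setminus\{u\}$. There are finitely many pairs $(A,B)$. So for almost every $b$, the derivative $T'(b)$ equals the derivative of an expression~\eqref{eq:cluster} that is valid at $b$.

Under the hypotheses of (P2), \eqref{eq:sandwich} gives $0<T<1$ on $(a,a')$. There $B\ne\emptyset$, so the first sum in~\eqref{eq:cluster} is at least $1$. Some term of the second sum must then be positive, and so $T'\ge1$ almost everywhere on $(a,a')$. Since $T$ is monotone,
\[
Y(s')-Y(s)\ge T(a'-)-T(a+)\ge a'-a=(s'-s)-\big(Y(s')-Y(s)\big). \qedhere
\]
\end{proof}

\subsection{Reduction to a single profile.}

Let $\xi$ be an exponential variable with mean $1$. For a function $Y$ satisfying (P1), define
\[
\mu(Y)=\E[Y(\xi)],\qquad S_Y(b)=\E\big[Y(\xi)\,\one_{\xi>b}\big],\qquad
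\Gamma(Y)=\int_0^1\min\big\{x'(t),\,S_Y(\theta(t))\big\}\,dt .
\]

\begin{lemma}\label{lem:reduction}
If $\Gamma(Y)\ge\alpha\,\mu(Y)$ for every profile $Y$ of an instance, then $\E[\ALG]\ge\alpha\,\E[\OPT]$ for $\RS[\theta]$ on that instance.
\end{lemma}

\begin{proof}
Fix $t$, and let $R=\{u:Z_u>\theta(t)\}$ and $q=\pi(H(t)\one_R)$. The inequality in~\eqref{eq:layers} holds for all $Z$ and $q$, so we may apply it to this random $q$:
\[
M(H(t)\one_R)=H(t)\sum_{u\in R}q_u+\Phi(q)\ \ge\ \sum_{u\in R}\Big(H(t)\,q_u+\int_{q_u}^\infty Y_{u,z}(Z_u)\,dz\Big).
\]
Fix $u$ and condition on $Z_{-u}$. On the event $u\in R$, the vector $q$ does not depend on $Z_u$. Denote its $u$th coordinate on this event by $\bar q$. The conditional expectation of the contribution of $u$ is
\[
H(t)e^{-\theta(t)}\,\bar q+\int_{\bar q}^\infty S_{Y_{u,z}}(\theta(t))\,dz\ \ge\ \int_0^\infty\min\big\{x'(t),\,S_{Y_{u,z}}(\theta(t))\big\}\,dz .
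\]
Integrating over $t$ and using Lemma~\ref{lem:reward}, we obtain $\E[\ALG]\ge\sum_u\int_0^\infty\E[\Gamma(Y_{u,z})]\,dz$. On the other hand, Lemma~\ref{lem:duality} and~\eqref{eq:layers} give $\E[\OPT]=\sum_u\int_0^\infty\E[\mu(Y_{u,z})]\,dz$.
\end{proof}

\subsection{Warm-up and two-phase schedules.}

As a warm-up, take $\theta(t)=t$. By (P1) we have $\mu(Y)\le1$ and $S_Y(t)\ge e^{-t}\mu(Y)$. So $\Gamma(Y)\ge(1-1/e)\mu(Y)$, which recovers the classical ratio.

To do better we start slowly and finish fast. A \emph{two-phase schedule} for a target ratio $\alpha$ switches at time $t_1=1-\alpha$ to the equation $\theta'=1+\theta$. With $\theta_1=\theta(t_1)$ and $x_1=x(t_1)$, this means
\[
1+\theta(t)=(1+\theta_1)\,e^{t-t_1}\qquad(t\ge t_1).
\]
We will use the function $\psi(b)=\E[\xi\one_{\xi\le b}]=1-(1+b)e^{-b}$. Expanding it in powers of $x=x(t)$ gives
\begin{equation}\label{eq:psi}
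\psi(\theta(t))=\sum_{k\ge2}\frac{x^k}{k(k-1)}\le\frac{x^2}{2(1-x_1)}\qquad(t\le t_1).
\end{equation}

\begin{lemma}\label{lem:twophase}
For a two-phase schedule and any $Y$ satisfying (P1),
\begin{equation}\label{eq:gamma}
\Gamma(Y)\ \ge\ \E[Y(\xi)\tau(\xi)]-\int_0^{t_1}\big(\mu(Y)-x'(t)\big)^+dt .
\end{equation}
If $\mu(Y)\ge\sup_{t<t_1}x'(t)$, then the right-hand side is at least $\alpha\,\mu(Y)+\delta$, where
\[
\delta=x(1)-\alpha-\int_0^{t_1}\psi(\theta(t))\,dt .
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(Y)$. By Fubini's theorem, $\int_0^1S_Y(\theta(t))\,dt=\E[Y(\xi)\tau(\xi)]$. In the second phase, $x'=1-\psi(\theta)=\E[\xi\one_{\xi>\theta}]\ge S_Y(\theta)$, so taking the minimum with $x'$ loses nothing. In the first phase it loses at most $(\mu-x')^+$, because $S_Y\le\mu$. This proves~\eqref{eq:gamma}.

For the second claim, $Y(s)\le s$ gives $S_Y\ge\mu-\psi$. Also $\int_{t_1}^1\psi(\theta(t))\,dt=\alpha-x(1)+x_1$. Hence $\E[Y(\xi)\tau(\xi)]\ge\mu+\delta-x_1$. The integral in~\eqref{eq:gamma} equals $t_1\mu-x_1$, and $1-t_1=\alpha$.
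\end{proof}

\section{Edge-weighted matching with integral arrival rates.}\label{sec:int}

We use the two-phase schedule with
\[
\alpha=0.779,\qquad t_1=0.221,\qquad \theta_1=0.1535,\qquad x(t)=x_1\,t/t_1\quad(t\le t_1).
\]

\begin{theorem}\label{thm:int}
For edge-weighted online stochastic matching with integral arrival rates, and more generally whenever all $r_v\ge1$, algorithm $\RS[\theta]$ with this schedule achieves a competitive ratio of at least $0.779$.
\end{theorem}

\subsection{Properties of the schedule.}

Let $\sigma(s)=\tau(s)-\alpha$ and $g(\lambda)=\E[\min(\xi,\lambda)\,\sigma(\xi)]$.

\begin{lemma}\label{lem:numbers}
For this schedule, (a) $\delta>0$; (b) $\sigma$ is concave and $\sigma(1)<0$; (c) $g(1)>0$.
\end{lemma}

\begin{proof}
We have $x_1=0.142299\ldots$, $\theta(1)=1.513813\ldots$ and $x(1)=0.77993\ldots$.

(a) By~\eqref{eq:psi}, $\int_0^{t_1}\psi(\theta(t))\,dt\le t_1x_1^2/(6(1-x_1))<0.00087$, which is less than $x(1)-\alpha$.

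(b) The function $H$ increases in each phase. At $t_1$ it jumps from less than $0.76$ to $1.1535$. So $\theta$ is convex and $\tau$ is concave. Moreover $\tau(1)=t_1+\ln(2/1.1535)<0.772$.

(c) For $Y(s)=\min(s,1)$, we have $S_Y(b)=1-1/e-\psi(b)$ if $b\le1$, and $S_Y(b)=e^{-b}$ if $b\ge1$. Split $\E[Y(\xi)\tau(\xi)]=\int_0^1S_Y(\theta(t))\,dt$ at the times $t_1$ and $\tau(1)$. The three parts are
\begin{align*}
t_1(1-1/e)-\int_0^{t_1}\psi(\theta(t))\,dt&>0.1388,\\
(1-1/e-x_1)-\frac1e\ln\frac{2}{1+\theta_1}&>0.2873,\\
\int_1^{\theta(1)}\frac{e^{-s}}{1+s}\,ds&>0.0664 .
\end{align*}
Their sum exceeds $0.4925$, while $\alpha(1-1/e)<0.49243$.
\end{proof}

Since $\sigma(1)<0<1-\alpha$, there is a point $s^*>1$ with $\sigma<0$ on $[0,s^*)$ and $\sigma>0$ on $(s^*,\infty)$.

\begin{lemma}\label{lem:g}
The function $g$ satisfies (a) $g(\lambda)\ge0$ for $\lambda\ge1$; (b) $g(a+2)\ge g(a)$ for $a\ge0$; (c) $g(b)+g(2-b)\ge0$ for $0\le b\le1$.
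\end{lemma}

\begin{proof}
We have $g'(\lambda)=\E[\sigma(\xi)\one_{\xi>\lambda}]$ and $g''(\lambda)=-e^{-\lambda}\sigma(\lambda)$. So $g'$ increases on $[0,s^*]$ and is positive afterwards. It follows that $g$ first decreases, possibly on an empty interval, and then increases. As $g(0)=0<g(1)$, we get (a). We also get $g(a)\le\max\{g(0),g(a+2)\}=g(a+2)$, which is (b).

For $0\le\rho\le1$ we have $\sigma(1-\rho)<0$. By concavity of $\sigma$,
\[
g''(1-\rho)+g''(1+\rho)\ \ge\ -e^{-1-\rho}\big(\sigma(1-\rho)+\sigma(1+\rho)\big)\ \ge\ -2e^{-1-\rho}\sigma(1)>0 .
\]
So $\rho\mapsto g(1-\rho)+g(1+\rho)$ is convex on $[0,1]$, with derivative $0$ at $\rho=0$. It is therefore at least $2g(1)$, which gives (c).
\end{proof}

\subsection{Analysis of the algorithm.}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
By Lemmas~\ref{lem:shape} and~\ref{lem:reduction}, it suffices to show that $\Gamma(Y)\ge\alpha\mu(Y)$ whenever $Y$ satisfies (P1) and the conclusion of (P2). If $\mu(Y)\ge x_1/t_1$, this follows from Lemma~\ref{lem:twophase}, since $\delta>0$. Otherwise the integral in~\eqref{eq:gamma} vanishes, and we must show that $\E[Y(\xi)\sigma(\xi)]\ge0$.

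We may replace $Y$ by any function $\bar Y$ with $Y\le\bar Y$ on $[0,s^*]$ and $Y\ge\bar Y$ on $[s^*,\infty)$, because this can only decrease $\E[Y(\xi)\sigma(\xi)]$. Let $\ell=Y(s^*)\le s^*$.

\begin{itemize}
\item \textbf{Case 1:} $\ell=0$. Take $\bar Y=0$.
\item \textbf{Case 2:} $\ell\ge1$. By (P1) we can take $\bar Y(s)=\min(s,\ell)$. Its value is $g(\ell)\ge0$.
\item \textbf{Case 3:} $0<\ell<1$. Let $b=2\ell-s^*<1$, so that the line $(s+b)/2$ passes through $(s^*,\ell)$. By (P2), for $s<s^*$ either $Y(s)=0$ or $Y(s)\le(s+b)/2$. Likewise, for $s>s^*$ either $Y(s)\ge1$ or $Y(s)\ge(s+b)/2$. So we can take
\[
\bar Y(s)=\min\big\{s,\ 1,\ (s+b)^+/2\big\}.
\]
If $b\ge0$, then $2\bar Y(s)=\min(s,b)+\min(s,2-b)$, and the value is $\frac12(g(b)+g(2-b))$. If $b<0$, then $2\bar Y(s)=\min(s,2-b)-\min(s,-b)$, and the value is $\frac12(g(2-b)-g(-b))$. Both are nonnegative by Lemma~\ref{lem:g}.\qedhere
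\end{itemize}
\end{proof}

\section{Non-integral arrival rates.}\label{sec:gen}

Without (P2), a profile can be $\min(s,\lambda)$ for a tiny $\lambda$. This corresponds to a rare and valuable type, and the schedule must start more slowly to leave room for it. We use the two-phase schedule with
\[
\alpha=0.7,\qquad t_1=0.3,\qquad\theta_1=0.095,\qquad x(t)=x_1\,(t/t_1)^2\quad(t\le t_1).
\]

\begin{theorem}\label{thm:gen}
For edge-weighted online stochastic matching with arbitrary arrival rates, algorithm $\RS[\theta]$ with this schedule achieves a competitive ratio of at least $0.7$.
\end{theorem}

\begin{proof}
We have $x_1=0.090627\ldots$, $\theta(1)=1.205059\ldots$ and $x(1)=0.700325\ldots$. In the first phase $x'(t)=\kappa t$, where $\kappa=2x_1/t_1^2=2.0139\ldots$. By~\eqref{eq:psi},
\[
\int_0^{t_1}\psi(\theta(t))\,dt\le \frac{t_1x_1^2}{10(1-x_1)}<0.00028,
\]
so $\delta>0$. Lemma~\ref{lem:twophase} therefore settles every profile with $\mu(Y)\ge\kappa t_1$.

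Let $\mu=\mu(Y)\le\kappa t_1$, and define $\lambda$ by $\mu=1-e^{-\lambda}$. Note that $\lambda<1<\theta(1)$. The function $Y(s)-\min(s,\lambda)$ has mean zero at $s=\xi$. By (P1) it is nonpositive on $[0,\lambda]$ and nondecreasing afterwards, so it changes sign at most once, from negative to positive. Since $\tau$ is nondecreasing, $\E[Y(\xi)\tau(\xi)]\ge\E[\min(\xi,\lambda)\tau(\xi)]$. By~\eqref{eq:gamma},
\[
\Gamma(Y)-\alpha\mu\ \ge\ D(\mu):=\E[\min(\xi,\lambda)\tau(\xi)]-\frac{\mu^2}{2\kappa}-\alpha\mu .
\]
It remains to show that $D\ge0$ on $[0,\kappa t_1]$. At the endpoints, $D(0)=0$, and $D(\kappa t_1)\ge\delta>0$ by Lemma~\ref{lem:twophase}.

Let $I(\lambda)=\int_\lambda^{\theta(1)}e^{-s}\tau'(s)\,ds=\int_{\tau(\lambda)}^1e^{-\theta(t)}\,dt$. Differentiating with respect to $\mu$ gives
\[
D'(\mu)=\tau(\lambda)+e^\lambda I(\lambda)-\mu/\kappa-\alpha,\qquad D''(\mu)=e^{2\lambda}I(\lambda)-1/\kappa .
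\]
We have $I(\theta_1)=\int_{\theta_1}^{\theta(1)}\frac{e^{-s}}{1+s}\,ds\in(0.4092,\,0.41)$. Hence
\[
D'(0)=(t_1-t_1x_1/3)+I(\theta_1)-0.7>0.2909+0.4092-0.7>0 .
\]

We claim that $D''$ is decreasing. The derivative of $e^{2\lambda}I(\lambda)$ is $-e^{2\lambda}J(\lambda)$, where $J(\lambda)=e^{-\lambda}\tau'(\lambda)-2I(\lambda)$. So we need $J>0$.
\begin{itemize}
\item For $0<\lambda<\theta_1$, let $t=\tau(\lambda)$. Then $e^{-\lambda}\tau'(\lambda)=e^{-2\lambda}/(\kappa t)>0.41/t$, whereas $2I(\lambda)\le2(0.71-t)<0.26/t$.
\item For $\theta_1<\lambda<\theta(1)$, we have $\tau'(\lambda)=1/(1+\lambda)$ and $J'(\lambda)=\lambda e^{-\lambda}/(1+\lambda)^2>0$. Also $J(\theta_1+)>0.83-0.82>0$.
\end{itemize}
Thus $D$ is convex on an initial interval and concave on the rest. It is nonnegative on the convex part, because $D(0)=0$ and $D'(0)>0$. It is nonnegative on the concave part, because it is nonnegative at both ends of that part. Lemma~\ref{lem:reduction} completes the proof.
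\end{proof}

Brubach et al.~\cite{BSSX} also consider \emph{stochastic rewards}. There each arrival may probe one edge, which is present with a given probability, and they obtain $1-1/e$ for arbitrary weights and rates. Theorem~\ref{thm:gen} improves this in a special case.

\begin{corollary}
With stochastic rewards, arbitrary weights and arbitrary rates, a ratio of $0.7$ is achievable if the success probability $p_v$ of a probe depends only on the arriving type $v$.
\end{corollary}

\begin{proof}
Each arrival is probed at most once, so we may flip one coin per arrival in advance. This splits $v$ into a successful type of rate $p_vr_v$ and a type with all weights $0$. The offline optimum of the split instance is at least that of any offline probing strategy. Run $\RS$ on the split instance, and choose each probe as though the arrival were successful. A failed probe changes nothing, exactly like an arrival with all weights $0$.
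\end{proof}

\section{An upper bound for integral arrival rates.}\label{sec:hard}

We add weights to the graph that gives the bound $1-e^{-2}$ in~\cite{MOS}.

\begin{theorem}
For edge-weighted online stochastic matching with integral arrival rates, no online algorithm achieves a competitive ratio of $0.842$.
\end{theorem}

\begin{proof}
Take $m$ offline vertices, each with a \emph{private} type that is adjacent only to it, with weight $1$. Add $k=\lceil m/e\rceil$ \emph{shared} types, each adjacent to all offline vertices with weight $w=1-e^{-\beta}$, where $\beta=0.84$. All rates are $1$, so $n=m+k$.

With high probability, $(1-1/e)m\pm o(m)$ distinct private types appear, and there are $m/e\pm o(m)$ shared arrivals. Hence $\E[\OPT]\ge(1-1/e+w/e)m-o(m)$.

Let $q_j=1-(1-1/n)^j$ and $b_j=\frac kn\sum_{i=0}^{j-1}(w-q_i)^+$. We claim that with $j$ rounds left and $s$ unmatched vertices, no online algorithm collects more than $sq_j+b_j$ in expectation. This holds for $j=0$. By induction, one more round adds at most $\frac sn(1-q_j)+\frac kn(w-q_j)^+$, which gives the claim for $j+1$. Therefore
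\[
\frac{\E[\ALG]}{m}\le1-\frac1e+\frac1e\int_0^\beta\big(e^{-t}-e^{-\beta}\big)\,dt+o(1)=1-\frac{(1+\beta)e^{-\beta}}{e}+o(1).
\]
Dividing by $1-e^{-1-\beta}$, the ratio is at most $1-\beta/(e^{1+\beta}-1)+o(1)$, and $1-\beta/(e^{1+\beta}-1)<0.8415$.
\end{proof}

\section{Conclusion and future directions.}

The optimal edge-weighted ratio now lies in $[0.700,\,0.703]$ for arbitrary rates, and in $[0.779,\,0.842]$ for integral rates. We have not determined either constant exactly.

The larger gap is in the integral case, where the profile $\min(s,1)$ is nearly tight in our analysis. Lemma~\ref{lem:reduction} gives no credit for the part of a type that the offline solution assigns to a vertex that is no longer available. The algorithm can often send that part to another neighbor, and accounting for this seems the most direct way to a better ratio. It also remains open to beat $1-1/e$ for stochastic rewards with arbitrary weights, rates and edge-dependent probabilities.

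\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:duality}.}\label{apx:duality}

We show that the optimal basis has the same distribution in the two problems. The computation is in the spirit of Postnikov's volume formula for Minkowski sums of simplices~\cite{Post}.

Both sides are continuous in $w$, so assume that the weights are positive and linearly independent over $\mathbb Q$. Consider the transportation LP with capacities $c_u$ and supplies $d_v$, with a slack variable at each node. Its bases are the rooted spanning forests on $U\cup V$, where the roots are the nodes whose slack is basic.

A forest determines a dual vector $(q,\gamma)$, which vanishes at the roots and satisfies $q_u+\gamma_v=w_{uv}$ on forest edges. It also determines the basic variables. Let $\phi_i$ be the flow from node $i$ to its parent, or its slack if $i$ is a root. Then
\begin{equation}\label{eq:forest}
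\phi_u=c_u-\sum_{v\text{ child of }u}\phi_v,\qquad \phi_v=d_v-\sum_{u\text{ child of }v}\phi_u .
\end{equation}
Call the forest \emph{feasible} if $\phi\ge0$. By the choice of weights, the LP has a unique optimal solution. So if no basic variable of any forest vanishes, exactly one dual-feasible forest is feasible. Fix a forest, and let $k_v$ be the number of children of $v$. We compute its probability of being feasible in two settings.

\textbf{Poisson supplies.} Let $N_v$ be the number of arrivals of type $v$. Take $c_u=1$ and $d_v=N_v+\varepsilon$, where $0<\varepsilon<1/(|V|+1)$. Then no basic variable vanishes. Let $m_i$ be the number of types in the subtree of node $i$, including $i$ itself.

In a feasible forest, $0\le\phi_v\le1$ for each non-root type $v$. Induction from the leaves in~\eqref{eq:forest} then gives $\phi_u=1-m_u\varepsilon$ and $\phi_v=N_v-k_v+m_v\varepsilon$. This forces $N_v=k_v$ for non-root types and $N_v\ge k_v$ for root types. Conversely, these conditions imply $\phi\ge0$. So the forest is feasible with probability
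\begin{equation}\label{eq:prob}
\prod_{v\text{ non-root}}\Pr[N_v=k_v]\ \prod_{v\text{ root}}\Pr[N_v\ge k_v].
\end{equation}
A feasible forest remains feasible at $\varepsilon=0$. It also remains feasible if we then add one arrival of type $v$. Indeed, along the path from $v$ to its root, this raises $\phi$ by $1$ at each type and lowers it from $1$ to $0$ at each offline vertex. So for the optimal forest, $\gamma_v$ is the increase in $\OPT$ caused by one more arrival of type $v$. Since $N_v$ is Poisson, $\partial\,\E[\OPT]/\partial r_v=\E[\gamma_v]$.

\textbf{Exponential capacities.} Take $c=Z$ and $d=r$. Almost surely no basic variable vanishes. By~\eqref{eq:forest}, the map from $(\phi_u)_{u\in U}$ to $Z$ is affine and triangular with unit diagonal. In these coordinates, feasibility means that $\phi_u\ge0$ for all $u$ and $\sum_{u\text{ child of }v}\phi_u\le r_v$ for all $v$. Moreover,
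\[
\sum_uZ_u=\sum_{u\text{ root}}\phi_u+\sum_{v\text{ non-root}}r_v+\sum_{v\text{ root}}\ \sum_{u\text{ child of }v}\phi_u .
\]
So the integral of the density $\exp(-\sum_uZ_u)$ over the feasible region factors. A root $u$ contributes $1$. A non-root type contributes $e^{-r_v}r_v^{k_v}/k_v!=\Pr[N_v=k_v]$. A root type contributes the probability that $k_v$ independent exponentials sum to at most $r_v$, which is $\Pr[N_v\ge k_v]$. The product is again~\eqref{eq:prob}. In this setting, LP duality gives $\partial\,\E[M(Z)]/\partial r_v=\E[\gamma_v]$.

The optimal forest, and hence $\gamma$, has the same distribution in both settings. So $\E[\OPT]$ and $\E[M(Z)]$ have the same gradient in $r$. Both tend to $0$ as $r\to0$, so they are equal.\qed

\subsection{Proof of Lemma~\ref{lem:transfer}.}\label{apx:transfer}

Let $O_k$ be the expected offline optimum for $k$ I.I.D.\ arrivals, and let $O=\E[M(Z)]$ be the expected optimum in the Poisson model. Keeping a random subset of the arrivals shows that $O_k\ge\min(k/n,1)\,O_n$. Averaging over a Poisson number $k$ with mean $n$ gives $O\ge(1-n^{-1/2})\,O_n$.

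The $n$-round algorithm agrees with the Poisson algorithm until time $\min(T_n,1)$. Let $\bar H=\sup_tH(t)$. After $T_n$, the Poisson algorithm collects weight at rate at most $M(\bar H\one_U)$. Since $T_n$ has mean $1$ and variance $1/n$, we have $\E[(1-T_n)^+]\le n^{-1/2}$. So the expected loss is at most $n^{-1/2}M(\bar H\one_U)$.

Finally, restricting an optimal solution of $\LP(\bar H\one_U)$ to the vertices with $Z_u>\bar H$ shows that $O\ge e^{-\bar H}M(\bar H\one_U)$. Hence the $n$-round algorithm collects at least
\[
\big(\alpha-e^{\bar H}n^{-1/2}\big)\,O\ \ge\ \big(\alpha-O(n^{-1/2})\big)\,O_n
\]
in expectation.\qed

\end{document}
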